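\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hr}{\mathcal H_{rad}}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution with localized damping]{Soliton resolution for the focusing NLKG damped on an arbitrarily small set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic Klein--Gordon equation on $\R^3$ with an arbitrary nonzero, compactly supported damping. Without any symmetry, smallness or spectral assumption, we show that every solution either blows up, or sends a concentrated lump to spatial infinity, or splits in the energy norm into a free wave and a part which approaches a compact connected set of static solutions. In the radial case this gives soliton resolution at all energies: every global solution is one static solution plus a free wave plus $o(1)$. We then describe the radial phase space. Scattering or blow-up occurs on an open dense set, and the data attracted by the soliton with $n$ nodes form an analytic submanifold of codimension $n+1$, which meets the boundary of the scattering set. This soliton can be stabilized by $n+1$ scalar parameters of control, and not by fewer.
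\end{abstract}

\subjclass[2020]{35B40, 35L71, 37K40, 93D15}
\thanks{\textit{Keywords.} Klein--Gordon, focusing, soliton resolution, localized damping, observability.}
\maketitle
\tableofcontents

\section{Introduction}

The focusing cubic Klein--Gordon equation on $\R^3$,
\begin{equation}\label{KG}
\Box u+u=u^3,\qquad \Box=\partial_{tt}-\Delta,
\end{equation}
has solutions that disperse, solutions that blow up, and infinitely many static solutions, or solitons,
\begin{equation}\label{static}
-\Delta Q+Q=Q^3,\qquad Q\in H^1(\R^3).
\end{equation}
The soliton resolution conjecture predicts that global solutions decouple into solitons and free radiation. For the radial energy critical wave equation this is a theorem of Duyckaerts--Kenig--Merle \cite{DKM}. For \eqref{KG} the dynamics is classified below the ground state energy \cite{PS,IMN} and, by Nakanishi--Schlag \cite{NS}, slightly above it; see \cite{GK} for effective bounds. At higher energies the problem is open even for radial data, and the computations of Donninger--Schlag \cite{DS} indicate that the boundary of the scattering set becomes complicated.

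\subsection{Damping and the long time behavior of the NLKG}
Krieger and Xiang \cite{KX} asked what a damping acting on a small set, together with finitely many controls, can do to a focusing equation. They treated radial solutions close to $u\equiv1$ in a ball with a dissipative boundary condition. The equilibrium remains unstable there, but a finite dimensional control stabilizes it. Solitons and non-radial solutions were left as open problems.

Large solutions are well understood when the damping acts everywhere. For constant damping, Feireisl \cite{F} and Li--Zhao \cite{LZ} obtained decompositions into static solutions. Burq--Raugel--Schlag \cite{BRS} proved that every global radial solution converges to an equilibrium, and later allowed a damping which decreases slowly in time \cite{BRS2}. C\^ote--Martel--Yuan \cite{CMY} settled the one dimensional case. Below the ground state it is enough to damp outside a ball \cite{AIN}. In all these works the damping destroys the radiation, so that one half of the conjectured decomposition is absent.

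Here we consider real solutions of
\begin{equation}\label{DKG}
\Box u+u+a(x)u_t=u^3,\qquad a\in C_c(\R^3),\quad a\ge0,\quad a\not\equiv0 .
\end{equation}
The damping may be as weak as one likes and supported in a ball as small as one likes. Outside that ball the equation is \eqref{KG}. Radiation now survives, orbits are not precompact in the energy space, and no geometric control condition holds.

\subsection{The main results}
Let $\HH=H^1\times L^2(\R^3)$, with norm $\|\cdot\|$, and write $u[t]=(u(t),u_t(t))$. Let $S(t)$ be the free Klein--Gordon group. Since $u\mapsto u^3$ maps $H^1$ to $L^2$, equation \eqref{DKG} is locally well posed in both time directions and its flow maps are analytic local diffeomorphisms. The energy satisfies
\[
E(u[t])=\frac12\|u[t]\|^2-\frac14\int u^4dx,\qquad \frac{d}{dt}E(u[t])=-\int a u_t^2\,dx .
\]
The words \emph{global} and \emph{blow-up} refer to positive times.

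\begin{theorem}\label{thm1}
For every solution of \eqref{DKG} with data in $\HH$, exactly one of the following holds.
\begin{itemize}
\item[(i)] \emph{Blow-up} in finite time.
\item[(ii)] \emph{Escape:} $u$ is global and bounded, and there are $t_j\to\infty$, $|x_j|\to\infty$ such that
\[
\inf_j\|u(t_j)\|_{L^2(|x-x_j|\le1)}>0 .
\]
\item[(iii)] \emph{Resolution:} $u$ is global, and there are $u_+\in\HH$ and a compact connected set $\mathcal E\subset H^1$ of solutions of \eqref{static} such that
\[
\lim_{t\to\infty}\ \min_{Q\in\mathcal E}\|u[t]-(Q,0)-S(t)u_+\|=0 .
\]
\end{itemize}
\end{theorem}

In the radial case we use the classification of bound states due to Tang.

\begin{proposition}[Tang \cite{Tang}]\label{tang}
\emph{(a)} The radial solutions of \eqref{static} are $0$ and $\pm Q_n$, $n\ge0$, where $Q_n$ has exactly $n$ zeros in $r>0$.
\emph{(b)} The operator $-\Delta+1-3Q_n^2$ has no kernel in $H^1_{rad}$.
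\end{proposition}

Part (a) is Theorem 2 of \cite{Tang}. Part (b) comes from its proof: it expresses that the derivative of the shooting solution with respect to its initial value is unbounded at a bound state. We use (b) only for Theorems \ref{thm3} and \ref{thm4}. In the next three theorems $a$ is radial.

\begin{theorem}[Soliton resolution]\label{thm2}
For every global radial solution of \eqref{DKG} there are $Q\in\{0,\pm Q_0,\pm Q_1,\dots\}$ and $u_+\in\Hr$ such that
\begin{equation}\label{res}
\lim_{t\to\infty}\|u[t]-(Q,0)-S(t)u_+\|=0 .
\end{equation}
\end{theorem}

Thus $\Hr$ is the disjoint union of the blow-up set $\mathcal B$, the scattering set $\mathcal S$ (where $Q=0$), and the sets $\pm\M_n$ (where $Q=\pm Q_n$).

\begin{theorem}\label{thm3}
The sets $\mathcal B$ and $\mathcal S$ are open, and their union is dense in $\Hr$. For every $n\ge0$, the set $\M_n$ is an embedded analytic submanifold of codimension $n+1$, and $\M_n\cap\partial\mathcal S\ne\emptyset$.
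\end{theorem}

\begin{theorem}\label{thm4}
Let $n\ge0$ and let $\omega\neq\emptyset$ be a radial open set. There are radial $h_0,\dots,h_n\in C_c^\infty((0,1)\times\omega)$, and analytic functions $l_0,\dots,l_n$ on a neighborhood of $(Q_n,0)$ in $\Hr$, such that for data in this neighborhood the solution of
\[
\Box u+u+au_t=u^3+\sum_{k=0}^n l_k(u[0])\,h_k
\]
is global, satisfies \eqref{res} with $Q=Q_n$, and obeys $\sup_{t\ge0}\|u[t]-(Q_n,0)\|\le C\|u[0]-(Q_n,0)\|$. With fewer than $n+1$ such profiles $h_k$, the data for which some choice of coefficients gives \eqref{res} with $Q=Q_n$ form a meager set.
\end{theorem}

\begin{remark}
Theorems \ref{thm1} and \ref{thm2} require nothing of the linearized operators. Kernels, internal modes and threshold resonances are all allowed, and no Fermi golden rule as in \cite{SW} is assumed.
\end{remark}

\begin{remark}
We do not prove the conjecture for $a=0$. Nor do we describe alternative \emph{(ii)} further: an escaping lump no longer sees the damping, so its study is the undamped problem. The key rigidity statement, Theorem \ref{thm-an}, does concern the undamped equation \eqref{KG}.
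\end{remark}

Section \ref{s2} contains the strategy and the linear estimates, and Section \ref{s3} the rigidity theorem. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s4}, Theorem \ref{thm3} in Section \ref{s5}, and Theorem \ref{thm4} in Section \ref{s6}. Section \ref{s7} lists open questions. Two technical proofs are deferred to Appendix \ref{app}.

\section{The inhomogeneous linear problem and the strategy}\label{s2}

\subsection{The strategy}
The proof of Theorem \ref{thm1} has two parts.
\begin{itemize}
\item If nothing escapes, the late time limits of $u$ are localized solutions of \eqref{KG} which do not radiate and are static where $a>0$. We show that localized non-radiating solutions are analytic in $x$. The limits are therefore static everywhere.
\item We regard $au_t\in L^2_{t,x}$ as an observation. A Fourier transform in time, as in \cite{KX}, gives an observability inequality which is uniform in the length of the time interval. It turns the finiteness of the dissipation into Strichartz bounds for the remainder.
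\end{itemize}

\subsection{Estimates for the free equation}
Write $S(t)=e^{tA}$ with $Az=(z_2,\Delta z_1-z_1)$. Let $P_\lambda=\chi(D/\lambda)$, where $\chi$ is smooth, radial, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We use the standard dispersive and Strichartz estimates (see \cite[Chapter 2]{NS}):
\begin{gather}
\|e^{it\jp\nabla}P_\lambda\|_{L^1\to L^\infty}\lesssim\lambda^{5/2}|t|^{-3/2}\qquad(\lambda\ge1),\label{disp}\\
\|(S(t)f)_1\|_{L^{5/2}L^{20/3}}+\|(S(t)f)_1\|_{L^3W^{1/9,6}}\lesssim\|f\|.\label{str}
\end{gather}
Here \eqref{str} follows by Sobolev embedding from the admissible pairs $(\frac52,\frac{30}7)$ and $(3,\frac{18}5)$, which cost $\frac23$ and $\frac59$ of a derivative. By density, $S(t)f\rightharpoonup0$ and $\|(S(t)f)_1\|_{L^4}\to0$ as $|t|\to\infty$. H\"older's inequality gives
\begin{equation}\label{hold}
\|v\|_{L^3L^6}^3\le\|v\|_{L^\infty L^4}^{1/2}\|v\|_{L^{5/2}L^{20/3}}^{5/2}.
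\end{equation}
It will be combined with the following \emph{continuity argument}: if $y(t)\geq0$ is continuous, vanishes initially, and satisfies $y\le C+\eps(y+y^{5/2})$ with $\eps$ small in terms of $C$, then $y\le2C$.

Set $\rho=\jp x^{-3}$. For a function space $G$, the space $\rho^kG$ has the norm $\|\rho^{-k}f\|_G$. The next lemma is classical; a proof is in Appendix \ref{app}.

\begin{lemma}\label{led}
$\|\rho S(t)\rho\|_{\HH\to\HH}\lesssim\jp t^{-3/2}$.
\end{lemma}

On a time interval $I$ let $N=L^1\HH+L^2(\rho\HH)$. For $z\in C(I;\HH)$ let
\[
\|z\|_Y=\|z_1\|_{L^{5/2}L^{20/3}}+\|z_1\|_{L^3L^6}+\|\rho z\|_{L^2\HH},\qquad \|z\|_X=\|z\|_Y+\|z\|_{L^\infty\HH}.
\]

\begin{lemma}\label{free}
If $z'=Az+F$ on an interval $I$ starting at $t_0$, then $\|z\|_{X}\lesssim\|z(t_0)\|+\|F\|_{N}$, uniformly in $I$. If $I=[t_0,\infty)$ and $F\in N$, then $S(-t)z(t)$ converges in $\HH$.
\end{lemma}

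\begin{proof}
Lemma \ref{led} and the $TT^*$ argument give $\|\rho S(t)f\|_{L^2\HH}\lesssim\|f\|$ and $\|\int S(-s)\rho g\,ds\|\lesssim\|g\|_{L^2\HH}$. The part of $F$ in $L^1\HH$ is handled by Minkowski's inequality. For the other part, use Young's inequality for the weighted norm and the Christ--Kiselev lemma for the two Strichartz norms, whose time exponents exceed $2$. The last assertion follows by the Cauchy criterion.
\end{proof}

\subsection{An observability inequality}
We consider perturbations $B$ of $A$, measured by the operator norm of $\rho^{-1}B\rho^{-1}$ on $\HH$.

\begin{defi}\label{def-obs}
$B$ is \emph{observable} if $\rho^{-1}B\rho^{-1}$ is compact on $\HH$ and if, for each $\tau\in\R$, the system
\[
(A+B)\varphi=i\tau\varphi,\qquad a\varphi_2=0
\]
has no nonzero complex solution in $\rho^{-1}\HH$ when $\tau\neq0$, and none in $\HH$ when $\tau=0$.
\end{defi}

This is a Hautus type condition; compare \cite{BZ}. We shall verify it by elliptic unique continuation: if $V$ is bounded, a solution of $\Delta\phi=V\phi$ in $\R^3$ which vanishes on an open set is zero.

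\begin{proposition}\label{obs}
Let $\mathfrak B$ be a compact set of observable operators. There are $\ell,\eps,C>0$ with the following property. Let $B(t)$ be continuous on $I=[t_0,t_1]$ and suppose that, on each subinterval of length at most $2\ell$, it stays within $\eps$ of one element of $\mathfrak B$. Then every solution of $z'=(A+B(t))z+F$ on $I$ satisfies
\begin{equation}\label{eq-obs}
\|z\|_{X}\le C\big(\|z(t_0)\|+\|z(t_1)\|+\|az_2\|_{L^2L^2}+\|F\|_{N}\big).
\end{equation}
The same holds with $\Hr$ in place of $\HH$ throughout.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be convolution in time with $1_{t\ge0}\,\rho S(t)\rho$. It is bounded on $L^2(\R;\HH)$, whose norm we write $|\cdot|$.

\emph{Step 1: constant $B$.} Let $B\in\mathfrak B$ and $W=\rho^{-1}B\rho^{-1}$. We claim that
\begin{equation}\label{frozen}
|f|\lesssim|f-\mathcal KWf|+\|af_2\|_{L^2L^2}.
\end{equation}
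Since $W$ is compact, $t\mapsto\rho S(t)\rho W$ is norm continuous, and it is integrable by Lemma \ref{led}. Hence $M(\tau)=\int_0^\infty e^{-i\tau t}\rho S(t)\rho W\,dt$ is compact, continuous in $\tau\in\R$, and tends to $0$ as $|\tau|\to\infty$. By Plancherel's theorem it suffices to prove
\[
\|\phi\|\lesssim\|\phi-M(\tau)\phi\|+\|a\phi_2\|_{L^2}
\]
uniformly in $\tau$. If this fails along $(\tau_j,\phi_j)$ with $\|\phi_j\|=1$, then $\tau_j$ is bounded, and a subsequence converges to $(\tau,\phi)$ with $\phi=M(\tau)\phi\ne0$ and $a\phi_2=0$. The function
\[
\varphi=\rho^{-1}\phi=\int_0^\infty e^{-i\tau t}S(t)B\varphi\,dt
\]
solves $(i\tau-A)\varphi=B\varphi$. If $\tau=0$, the integral equals $-A^{-1}B\varphi\in\HH$. This contradicts Definition \ref{def-obs}. Finally, \eqref{frozen} is stable under small changes of $W$, so its constant is uniform on $\mathfrak B$.

\emph{Step 2: slowly varying $B$.} Let $f=1_I\rho z$ and $W(t)=\rho^{-1}B(t)\rho^{-1}$. Duhamel's formula reads $f=\mathcal KWf+h$ on $\R$, where
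\[
\rho^{-1}h=1_{t\ge t_0}S(t-t_0)z(t_0)-1_{t>t_1}S(t-t_1)z(t_1)+\int_{-\infty}^tS(t-s)1_IF(s)\,ds .
\]
By Lemma \ref{free}, $|h|\lesssim\|z(t_0)\|+\|z(t_1)\|+\|F\|_N$. Take $\theta\in C_c^\infty(-1,1)$ such that the functions $\theta_j=\theta(t/\ell-j)$ satisfy $\sum_j\theta_j^2=1$. Let $W_j$ correspond to an element of $\mathfrak B$ within $\eps$ of $B(t)$ on $I\cap\operatorname{supp}\theta_j$. Then
\[
\theta_jf-\mathcal KW_j\theta_jf=\theta_jh+[\theta_j,\mathcal K]Wf+\mathcal K(W-W_j)\theta_jf .
\]
Minkowski's inequality gives
\[
\Big(\sum_j\big|[\theta_j,\mathcal K]g\big|^2\Big)^{1/2}\lesssim|g|\int_0^\infty\min(1,s/\ell)\jp s^{-3/2}ds\lesssim\ell^{-1/2}|g| .
\]
Apply \eqref{frozen} to each $\theta_jf$ and sum the squares:
\[
|f|\lesssim|h|+\|az_2\|_{L^2L^2}+(\ell^{-1/2}+\eps)|f| .
\]
For $\ell$ large and $\eps$ small the last term is absorbed. As $\|Bz\|_N\lesssim|f|$, Lemma \ref{free} gives \eqref{eq-obs}.
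\end{proof}

\subsection{Global solutions and their radiation}
The following lemma adapts arguments of Levine \cite{Le} and Cazenave \cite{Ca}. It is proved in Appendix \ref{app}.

\begin{lemma}\label{bdd}
If $u$ is a global solution of \eqref{DKG} with $\|u[0]\|\le M$, then $E(u[t])\ge0$ and $\|u[t]\|\le C(M)$ for all $t\ge0$. In particular
\[
D_u(T):=\int_T^\infty\!\!\int au_t^2\,dx\,dt\le E(u[0]).
\]
\end{lemma}

For such a solution, $u^3-au_t$ is bounded in $L^1(\R^3)$. So for every Schwartz pair $\phi$ and every $\tau\ge0$, \eqref{disp} gives
\begin{equation}\label{weak}
\Big|\frac d{dt}\jp{u[t],S(t-\tau)\phi}_\HH\Big|\le C(M,\phi)\jp{t-\tau}^{-3/2}.
\end{equation}
Taking $\tau=0$, we see that $S(-t)u[t]$ has a weak limit $u_+$. Following Tao \cite{Tao}, we call it the radiation of $u$.

\section{Rigidity of localized solutions}\label{s3}

A bounded continuous curve $\psi[\cdot]:\R\to\HH$ is \emph{non-radiating} if $S(-t)\psi[t]\rightharpoonup0$ both as $t\to+\infty$ and as $t\to-\infty$. It is \emph{localized} if $\sup_t\|\psi(t)\|_{L^4(|x|\ge R)}\to0$ as $R\to\infty$.

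\begin{theorem}\label{thm-an}
Let $U$ be a localized non-radiating solution of \eqref{KG}. Then $\int\theta(t)U(t,\cdot)\,dt$ is real analytic on $\R^3$ for every $\theta\in C_c^\infty(\R)$. Consequently, if $U_t=0$ on $\R\times\omega$ for some open set $\omega\ne\emptyset$, then $U$ is static.
\end{theorem}

The principle that the high frequencies of a compact solution are slaved to the low ones, and inherit their analyticity, is due to Hale--Raugel \cite{HR} for dissipative systems. Joly--Laurent \cite{JL} used it for unique continuation under the geometric control condition. Here the escape of waves to infinity takes the place of dissipation.

Let $\kappa=1/144$ and $\Omega(R,t_0)=\{|t-t_0|\le R,\ |x|\ge R-1\}$. Taking suprema over $R\ge1$ and $t_0\in\R$, define
\[
\|f\|_\Y=\sup R^{\kappa}\|1_{\Omega(R,t_0)}f\|_{L^3L^6},\qquad \|F\|_\Z=\sup R^{3\kappa}\|1_{\Omega(R,t_0)}F\|_{L^1L^2}.
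\]
Then $\|fgh\|_\Z\le\|f\|_\Y\|g\|_\Y\|h\|_\Y$. Translation by $y\in\R^3$ has norm $O(\jp y^2)$ on both spaces. Indeed, the translated region is covered by two regions of size $R/2$ if $R\ge2|y|+2$, and by $O(R)$ regions of size $1$ otherwise. In particular, convolution in $x$ with a Schwartz function is bounded on $\Y$ and on $\Z$.

\subsection{Decay at spatial infinity}
The next argument follows the scheme used by Killip--Visan \cite{KV} for almost periodic solutions of the wave equation.

\begin{lemma}\label{decay}
A localized non-radiating solution $U$ of \eqref{KG} belongs to $\Y$.
\end{lemma}

\begin{proof}
The function $\sigma(R)=\sup_{t_0}\|1_{\Omega(R,t_0)}U\|_{L^3L^6}$ is locally bounded. We first show that $\sigma(R)\to0$.

Let $\Gamma=\{t\ge t_0,\ |x|\ge R/2+t-t_0\}$. By finite speed of propagation, $U$ agrees on $\Gamma$ with the solution of $(\Box+1)w=1_\Gamma U^3$, $w[t_0]=U[t_0]$. By Lemma \ref{free} and \eqref{hold}, the norm $y(t)$ of $1_\Gamma U$ in $L^{5/2}([t_0,t];L^{20/3})$ satisfies $y\le C+o(1)y^{5/2}$ as $R\to\infty$. The continuity argument gives $y\le2C$ for large $R$. Then \eqref{hold} gives $\|1_\Gamma U\|_{L^3L^6}=o(1)$, uniformly in $t_0$. Eight sets $\Gamma$ cover $\Omega(R,t_0)$ when $R\ge4$, so $\sigma(R)\to0$.

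Now let $t_1=t_0-R/8$ and let $w$ be the free wave with $w[t_1]=U[t_1]$. Since $U$ is non-radiating,
\[
w(t)=\int_{-\infty}^{t_1}\frac{\sin((t-s)\jp\nabla)}{\jp\nabla}U(s)^3ds
\]
as a weak limit. As $U^3$ is bounded in $L^1$, \eqref{disp} gives $\|P_\lambda w(t)\|_{L^\infty}\lesssim\lambda^{5/2}R^{-1/2}$ for $t\ge t_0$. Since $w$ is bounded in $H^1$,
\[
\|w(t)\|_{L^4}\lesssim\lambda^{5/4}R^{-1/4}+\lambda^{-1/4}\lesssim R^{-1/24}\qquad\text{for }\lambda=R^{1/6}.
\]
By \eqref{hold} and \eqref{str}, $\|w\|_{L^3([t_0,\infty);L^6)}\lesssim R^{-\kappa}$. On $\{t_0\le t\le t_0+R/8,\ |x|\ge R-1\}$, the difference $U-w$ depends only on the values of $U^3$ in $\Omega(R/2,t_0)$. Therefore
\[
\sigma(R)\le CR^{-\kappa}+C\sigma(R/2)^3\le CR^{-\kappa}+\tfrac14\sigma(R/2)
\]
for large $R$. Iterating gives $\sigma(R)\lesssim R^{-\kappa}$.
\end{proof}

\subsection{The high frequency estimate}

\begin{lemma}\label{high}
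If $\psi$ is non-radiating and $(\Box+1)\psi=F\in\Z$, then
\[
\|(1-P_\lambda)\psi\|_\Y\lesssim\lambda^{-1/9}\|F\|_\Z\qquad\text{for }\lambda\ge4 .
\]
\end{lemma}

\begin{proof}
After applying $1-P_2$ and normalizing, we may assume that $\psi$ and $F$ have frequencies in $|\xi|\ge2$ and that $\|F\|_\Z\le1$.

\emph{Step 1: $\sup_t\|\jp x^\kappa\psi[t]\|\lesssim1$.} By time translation it suffices to take $t=0$. Since $\psi$ is non-radiating, $\Psi=\jp\nabla\psi(0)+i\psi_t(0)$ has two representations as a weak limit,
\begin{equation}\label{two}
\Psi=-i\int_0^{\pm\infty}e^{is\jp\nabla}F(s)\,ds .
\end{equation}
As in the method of Enss \cite{En}, we use one for outgoing and the other for incoming waves. Choose finitely many unit vectors $e_\nu$ and symbols $m_\nu$ of order zero, supported in $\{|\xi|\ge1,\ |\xi/|\xi|-e_\nu|\le\frac12\}$, with $\sum m_\nu=1$ for $|\xi|\ge2$. To estimate $m_\nu(D)\Psi$ on the half space $\pm x\cdot e_\nu\ge0$, we take the same sign in \eqref{two}. Then $s\,x\cdot e_\nu\ge0$, and hence
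\[
\big|x+s\xi/\jp\xi\big|\ge\tfrac13(|x|+|s|)\qquad\text{on }\operatorname{supp}m_\nu .
\]
Repeated integration by parts in $\xi$ shows that the kernel of $m_\nu(D)e^{is\jp\nabla}$ at $(x,y)$ is $O((|x|+|s|)^{-10})$ when $|y|\le\frac14(|x|+|s|)$ and $|x|+|s|\ge1$.

Given $R\ge0$, split $F=F_1+F_2$, where $F_2$ is the restriction of $F$ to $\{|y|<\frac14(R+|s|)-1\}$. A dyadic decomposition in $R+|s|$ gives $\|F_1\|_{L^1L^2}\lesssim\jp R^{-3\kappa}$. For $|x|\ge R$, the contribution of $F_2$ is $O(\jp x^{-7})$ pointwise. This follows from the kernel bound, the Cauchy--Schwarz inequality in $y$, and $\|F\|_{L^1([s,s+1];L^2)}\le1$. Thus
\[
\|\Psi\|_{L^2(|x|\ge R)}\lesssim\jp R^{-3\kappa},
\]
and so $\|\jp x^\kappa\Psi\|_{L^2}\lesssim1$. Step 1 follows because $\jp\nabla^{-1}$ maps $\jp x^{-\kappa}L^2$ to $\jp x^{-\kappa}H^1$.

\emph{Step 2.} Let $R\ge20$. On $\{|t-t_0|\le R/10,\ |x|\ge R-2\}$, the function $\psi$ agrees with the solution obtained by cutting off $\psi[t_0]$ and $F$ to $|x|\ge R/2$. By Step 1 and \eqref{str}, that solution has norm $O(R^{-\kappa})$ in $L^3W^{1/9,6}$ on this time interval. For $R\le20$ no cutoff is needed. Hence $\|\psi\|_\Y\lesssim1$ and $\|\psi(\cdot+y)-\psi\|_\Y\lesssim|y|^{1/9}$ for $|y|\le1$. It follows that
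\[
\|\psi(\cdot+y)-\psi\|_\Y\lesssim|y|^{1/9}\jp y^2\qquad\text{for all }y\in\R^3 .
\]
Integrate this against the convolution kernel of $P_\lambda$.
\end{proof}

\subsection{Analyticity: proof of Theorem \ref{thm-an}}
Fix a unit vector $e$ and $0<h\le1$. Let $\delta f=(f(\cdot+he)-f)/h$ and $b_n=\|\delta^nU\|_\Y/n!$. These numbers are finite by Lemma \ref{decay}. The function $\delta^nU$ is non-radiating, and $(\Box+1)\delta^nU=\delta^n(U^3)$. If $n\le1/h$, the discrete Leibniz formula involves only translations of length at most $1$. So Lemma \ref{high} yields
\[
\frac1{n!}\|(1-P_\lambda)\delta^nU\|_\Y\le\eps\sum_{i+j+k=n}b_ib_jb_k,\qquad\eps=C\lambda^{-1/9}.
\]
Fix $\lambda$ such that $3\eps(b_0+1)^2\le\frac12$. We have $P_\lambda\delta^n=P_\lambda(P_{2\lambda}\delta)^n$, and $P_{2\lambda}\delta$ is bounded on $\Y$ uniformly in $h$ and $e$. Hence, with $C_1$ independent of $h$ and $e$,
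\[
b_n\le\eps\sum_{i+j+k=n}b_ib_jb_k+C_1^n\qquad(1\le n\le1/h).
\]
For $0\le r\le1/(8C_1)$, the polynomial $g(r)=\sum_{1\le n\le1/h}b_nr^n$ therefore satisfies
\[
g\le\eps\big((b_0+g)^3-b_0^3\big)+\tfrac14 .
\]
Thus $g\le1$ implies $g\le\frac34$. Since $g(0)=0$, we get $g\le1$ on the whole interval, and so $b_n\le(8C_1)^n$.

Let $h\to0$. The function $f=\int\theta U\,dt$ then satisfies $\|(e\cdot\nabla)^nf\|_{L^6}\le C_\theta(8C_1)^nn!$ for all $n$ and $e$. By polarization and Sobolev embedding, $f$ is real analytic. If $U_t=0$ on $\R\times\omega$, the analytic function $\int\theta'U\,dt$ vanishes on $\omega$, hence on $\R^3$, for every $\theta$. So $U_t=0$. \qed

\subsection{Limits of damped solutions}

\begin{lemma}\label{lim}
Let $u^j$ be global solutions of \eqref{DKG} whose data $u^j[0]$ and radiations $u^j_+$ converge in $\HH$, and whose values $u^j(t)$ all lie in one compact subset of $L^4$. Let $t_j\to\infty$ be such that $D_{u^j}(t_j-\ell)\to0$ for every $\ell$. Then a subsequence of $u^j(t_j+\cdot)$ converges in $C_{loc}(\R;L^4)$ to a solution of \eqref{static}.
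\end{lemma}

\begin{proof}
The curves $u^j[\cdot]$ are bounded in $\HH$ and uniformly Lipschitz in $L^2\times H^{-1}$. By Ascoli's theorem, along a subsequence $u^j(t_j+\cdot)\to U$ in $C_{loc}(\R;L^4)$ and $u^j[t_j+s]\rightharpoonup U[s]$ for every $s$. The limit is bounded and localized, satisfies $aU_t=0$, and solves \eqref{KG}. It is continuous in $\HH$ by Duhamel's formula.

For a Schwartz pair $\phi$ let $g_j(s)=\jp{u^j[t_j+s],S(s)\phi}$. The two numbers
\[
g_j(-t_j)=\jp{S(t_j)u^j[0],\phi},\qquad g_j(+\infty)=\jp{S(t_j)u^j_+,\phi}
\]
tend to $0$, and $|g_j'(s)|\lesssim\jp s^{-3/2}$ by \eqref{weak}. Hence $|\jp{U[s],S(s)\phi}|\lesssim\jp s^{-1/2}$. So $U$ is non-radiating, and it is static by Theorem \ref{thm-an}.
\end{proof}

\section{Scattering around unstable equilibria}\label{s4}

We prove Theorem \ref{thm1}. In case (iii), $u(t)$ approaches a compact subset of $L^4$, so the three alternatives exclude each other. Let $u$ be global and suppose that (ii) fails.

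\subsection{The limit set}
Summing the Sobolev inequality over unit cubes $K$ gives
\[
\|u\|_{L^4(|x|\ge R)}^4\lesssim\|u\|_{H^1}^2\sup_{K\cap\{|x|\ge R\}\ne\emptyset}\|u\|_{L^4(K)}^2,
\qquad \|u\|_{L^4(K)}\lesssim\|u\|_{L^2(K)}^{1/4}\|u\|_{H^1}^{3/4}.
\]
Together with Lemma \ref{bdd}, this shows that $\{u(t):t\ge0\}$ is precompact in $L^4$. Its $\omega$-limit set $\mathcal E$ in $L^4$ is compact and connected. By Lemma \ref{lim} with $u^j=u$, the set $\mathcal E$ consists of solutions of \eqref{static}, and
\begin{equation}\label{slow}
\lim_{t\to\infty}\ \min_{Q\in\mathcal E}\ \sup_{|s|\le\ell}\|u(t+s)-Q\|_{L^4}=0\qquad\text{for every }\ell .
\end{equation}
The elements of $\mathcal E$ are bounded in $H^2$, so they tend to zero at infinity uniformly. The maximum principle then gives $|Q|\le Ce^{-|x|/2}$ on $\mathcal E$. In particular $\mathcal E$ is compact in $H^1$ and contained in $\rho^2H^2$.

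\subsection{The slowly varying part}
The set $\mathcal E$ need not be a manifold, so we replace modulation theory by the following construction. Choose $\beta=\mu\rho^4$ with $\mu>0$ so large that $3Q^2\le\beta/2$ for all $Q\in\mathcal E$. For $v\in\rho^{-1}L^2$ consider the equation
\begin{equation}\label{Phi}
(1-\Delta)q-q^3=\beta(v-q),\qquad q\in\rho^2H^2,\quad 3q^2\le\beta .
\end{equation}
It has at most one solution, since the difference of two solutions is annihilated by $1-\Delta$ plus a nonnegative potential. For $v=Q\in\mathcal E$ the solution is $q=Q$.

Write $L_Q=-\Delta+1-3Q^2$. The operator $L_Q+\beta:\rho^2H^2\to\rho^2L^2$ is an injective compact perturbation of $1-\Delta$, hence an isomorphism. By the implicit function theorem and uniqueness, \eqref{Phi} defines a smooth map $q=\Phi(v)$ on a neighborhood of $\mathcal E$ in $\rho^{-1}L^2$, with
\[
\Phi(Q)=Q,\qquad\Phi'(Q)=(L_Q+\beta)^{-1}\beta .
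\]

Since $L^4\subset\rho^{-1}L^2$, for large $t$ we may set $q(t)=\Phi(u(t))$ and $z=(u-q,u_t)$. Then $z$ is bounded in $\HH$, $\|z_1(t)\|_{L^4}\to0$, and $\operatorname{dist}_{H^1}(q(t),\mathcal E)\to0$. Equations \eqref{DKG} and \eqref{Phi} give
\[
z'=\big(A+B(u(t))\big)z+F,
\]
where
\[
B(v)z=\big(-\Phi'(v)z_2,\ (3\Phi(v)^2-\beta)z_1\big),\qquad F=\big(0,\ 3qz_1^2+z_1^3-au_t\big).
\]
The operator $\rho^{-1}B(v)\rho^{-1}$ is compact on $\HH$ and depends continuously on $v$.

\begin{lemma}
$B(Q)$ is observable for every $Q\in\mathcal E$.
\end{lemma}

\begin{proof}
The equation $(A+B(Q))\varphi=i\tau\varphi$ reads
\[
i\tau\varphi_1=\varphi_2-(L_Q+\beta)^{-1}\beta\varphi_2,\qquad i\tau\varphi_2=-(L_Q+\beta)\varphi_1 .
\]
Applying $L_Q+\beta$ to the first equation gives $L_Q\varphi_2=\tau^2\varphi_2$. If $a\varphi_2=0$, then $\varphi_2=0$ by unique continuation. For $\tau\ne0$, the first equation gives $\varphi_1=0$. For $\tau=0$ we have $\varphi_1\in H^1$, and the second equation gives $\varphi_1=0$ because $L_Q+\beta\ge1$.
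\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
By \eqref{slow}, Proposition \ref{obs} applies with $\mathfrak B=B(\mathcal E)$ on every interval $[T,t]$, once $T$ is large. We have $az_2=au_t\in L^2L^2$, and this function has compact support in $x$. Since $|q|\lesssim\rho^2$,
\begin{equation}\label{quad}
\|\rho^{-1}qz_1^2\|_{L^2L^2}\lesssim\|z_1\|_{L^\infty L^4}\|\rho z_1\|_{L^2H^1}.
\end{equation}
By \eqref{eq-obs}, \eqref{hold} and \eqref{quad}, the function $y(t)=\|z\|_{Y([T,t])}$ satisfies
\[
y\le C+\eps(T)(y+y^{5/2}),
\]
where $C$ is independent of $T$ and $t$, and $\eps(T)\to0$. The continuity argument gives $z\in Y([T,\infty))$ for large $T$. Then $B(u)z+F\in N([T,\infty))$, so $S(-t)z(t)$ converges in $\HH$ by Lemma \ref{free}. The limit is $u_+$, since $S(-t)(q(t),0)\rightharpoonup0$. This proves (iii), and Theorem \ref{thm1}.

For radial solutions, the inequality $|x||u(x)|\lesssim\|u\|_{H^1}$ excludes (ii). The set $\mathcal E$ is connected, and it is countable by Proposition \ref{tang}(a). So it is a single point, which proves Theorem \ref{thm2}. \qed

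\section{The radial phase space}\label{s5}

From now on all functions are radial. Fix a static solution $Q$, put $L=L_Q$, and let $\M(Q)$ be the set of data for which \eqref{res} holds. In terms of $z=u[\cdot]-(Q,0)$, equation \eqref{DKG} is
\[
z'=A_Qz+\mathcal N(z),\qquad A_Qz=(z_2,-Lz_1-az_2),\quad\mathcal N(z)=(0,3Qz_1^2+z_1^3).
\]
The operator $z\mapsto(0,3Q^2z_1)$ is observable on $\Hr$: use unique continuation for $\tau\ne0$ and Proposition \ref{tang}(b) for $\tau=0$. Hence \eqref{eq-obs} holds for solutions of $z'=A_Qz+F$. The continuity argument of Section \ref{s4} then gives, for global solutions with $\|u[0]\|\le M$,
\begin{equation}\label{unif}
\sup_{t\ge T}\|u(t)-Q\|_{L^4}\le\eps(M)\quad\Longrightarrow\quad\|z\|_{X([T,\infty))}\le C(M).
\end{equation}

\subsection{The linearized problem}
Let $\Pi$ be the projection onto the negative eigenspaces of $L$ in $L^2_{rad}$. Its rank $m$ is finite and the eigenfunctions decay exponentially. Write $z^-=(\Pi z_1,0)$ and $z^+=z-z^-$, and let $\HH^\pm$ be the corresponding subspaces.

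\begin{lemma}\label{green}
For $\xi\in\HH^+$ and $F\in N([T,\infty))$ there is a unique $z=\mathcal G(\xi,F)\in X([T,\infty))$ with $z'=A_Qz+F$ and $z^+(T)=\xi$. It satisfies $\|z\|_X\lesssim\|\xi\|+\|F\|_N$.
\end{lemma}

\begin{proof}
The form $J(z)=\jp{Lz_1,z_1}+\|z_2\|_{L^2}^2$ satisfies $J(z)=J(z^+)+J(z^-)$ and $\pm J(z^\pm)\simeq\|z^\pm\|^2$. The energy identity on $[T,t]$ gives
\[
J(z(t))+2\int_T^t\!\!\int az_2^2\le J(z(T))+C\|F\|_N\|z\|_X .
\]
Hence
\[
\|z(T)\|^2+\|z(t)\|^2+\|az_2\|^2_{L^2L^2}\lesssim\|z^+(T)\|^2+\|z^-(t)\|^2+\|F\|_N\|z\|_X .
\]
Inserting this in \eqref{eq-obs}, we obtain
\begin{equation}\label{twopt}
\|z\|_{X([T,t])}\lesssim\|z^+(T)\|+\|z^-(t)\|+\|F\|_{N}.
\end{equation}
If $z\in X([T,\infty))$, then $\|z^-(t)\|\lesssim\|\rho z(t)\|$ tends to zero along a sequence of times. This proves the bound and the uniqueness.

For $\xi=0$ and $F=0$, \eqref{twopt} shows that the linear map $z^-(T)\mapsto z^-(t)$ is injective on $\HH^-$, hence bijective. So for any $\xi$, $F$ and $j$ there is a solution $z^j$ with $(z^j)^+(T)=\xi$ and $(z^j)^-(T+j)=0$. By \eqref{twopt}, a subsequence of $z^j(T)$ converges, and the limiting solution lies in $X([T,\infty))$.
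\end{proof}

\subsection{Absence of returns}

\begin{lemma}\label{noret}
Let $u[0]\in\M(Q)$, and let $u^j[0]\in\M(Q)\cup\M(-Q)$ converge to $u[0]$. For every $\eps>0$ there is $T'$ such that $\sup_{t\ge T'}\|u^j(t)-Q\|_{L^4}\le\eps$ for all large $j$. In particular $\M(Q)\cap\overline{\M(-Q)}=\emptyset$ if $Q\ne0$.
\end{lemma}

\begin{proof}
From \eqref{res} we get the energy balance
\[
E(u[0])=E(Q,0)+\tfrac12\|u_+\|^2+D_u(0).
\]
The same identity holds for $u^j$, with the same term $E(Q,0)$. Since \eqref{weak} is uniform in $j$, we have $u^j_+\rightharpoonup u_+$. Also $\liminf D_{u^j}(0)\ge D_u(0)$. The left sides converge, so $u^j_+\to u_+$ strongly and $D_{u^j}(0)\to D_u(0)$. It follows that $D_{u^j}(s_j)\to0$ whenever $s_j\to\infty$. As $H^1_{rad}$ embeds compactly in $L^4$, Lemma \ref{lim} applies to every sequence $t_j\to\infty$.

Decrease $\eps$ so that no static solution lies at distance exactly $\eps$ from $Q$ in $L^4$. By Lemma \ref{lim}, there is $T'$ such that $\|u^j(t)-Q\|_{L^4}\ne\eps$ for all $t\ge T'$ and all large $j$. Increase $T'$ so that $\|u(T')-Q\|_{L^4}<\eps$. The claim follows by continuity.
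\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
The set $\mathcal B$ is open. Indeed, a solution which blows up eventually exceeds the bound of Lemma \ref{bdd}, and so do the nearby solutions.

\emph{The manifolds.} On $[T,\infty)$ let $|z|_T=\|z_1\|_{L^\infty L^4}+\|z_1\|_{L^3L^6}$. By H\"older's inequality, as in \eqref{quad},
\[
\|\mathcal N(z)-\mathcal N(\tilde z)\|_N\lesssim\eta\|z-\tilde z\|_X\qquad\text{if }|z|_T,|\tilde z|_T\le\eta\le1 .
\]
Fix $\eta$ so small that $z\mapsto\mathcal G(0,\mathcal N(z))$ has Lipschitz constant at most $\frac12$ on $\{z\in X:|z|_T\le\eta\}$. In this set, which contains functions of arbitrarily large energy, the equation
\begin{equation}\label{fix}
z=\mathcal G(\xi,\mathcal N(z))
\end{equation}
has at most one solution for each $\xi$.

Let $u[0]\in\M(Q)$ and $v=u[\cdot]-(Q,0)$. By \eqref{unif} we can fix $T$ such that $v\in X([T,\infty))$ and $|v|_T<\eta/2$. Then $v$ solves \eqref{fix} with $\xi=v^+(T)$. Since $\mathcal N:X\to N$ is a continuous polynomial, the implicit function theorem gives solutions $z(\xi)$, analytic in $\xi$ near $v^+(T)$. The points $(Q,0)+z(\xi)(T)$ form an analytic graph over an open subset of $\HH^+$. This graph is contained in $\M(Q)$ by Lemma \ref{free}.

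Conversely, let $u^j[0]\in\M(Q)$ converge to $u[0]$, and let $v^j=u^j[\cdot]-(Q,0)$. By Lemma \ref{noret}, \eqref{unif} and \eqref{hold}, there is $T'\ge T$ such that $|v^j|_{T'}<\eta/2$ for large $j$. Moreover $v^j\to v$ uniformly in $\HH$ on $[T,T']$. So $|v^j|_T<\eta$ for large $j$, and $u^j[T]$ lies on the graph by uniqueness in \eqref{fix}.

Pulling back by the flow, we conclude that $\M(Q)$ is an embedded analytic submanifold of codimension $m$. For $Q=0$ we have $m=0$, so $\mathcal S$ is open.

\emph{Density.} Let $m_n$ be the value of $m$ for $Q_n$. On each of the $n+1$ nodal domains $G$ of $Q_n$ we have $\jp{L(1_GQ_n),1_GQ_n}=-2\int_GQ_n^4<0$. Hence $m_n\ge n+1$. Each $\pm\M_n$ is therefore nowhere dense, and $\mathcal B\cup\mathcal S$ is dense by Baire's theorem.

\emph{The boundary of $\mathcal S$.} We use a genus argument familiar from parabolic problems; see for instance \cite{WW}. Take an injective linear map $\R^{n+1}\to H^1_{rad}\times\{0\}$. For every linear map $\iota:\R^{n+1}\to\Hr$ close to it, $E(\iota y)<0$ when $|y|$ is large. The evaluation $(\iota,y)\mapsto\iota y$ is a submersion on $\{y\ne0\}$. By the parametric transversality theorem, we can choose $\iota$ transverse on $\R^{n+1}\setminus\{0\}$ to all the $\pm\M_j$. Its image then misses $\pm\M_j$ whenever $m_j>n+1$, and in particular for $j>n$.

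The set $O=\iota^{-1}(\mathcal S)$ is open, symmetric, contains $0$, and is bounded by Lemma \ref{bdd}. Moreover $\iota(\partial O)\subset\partial\mathcal S\subset\bigcup_j\pm\M_j$. Let $F_j=\partial O\cap\iota^{-1}(\M_j)$ and suppose that $F_n=\emptyset$. Then the sets $\pm F_j$ with $0\le j<n$ cover $\partial O$. Consider the odd continuous map
\[
\partial O\to\R^n,\qquad y\mapsto\big(\operatorname{dist}(y,F_j)-\operatorname{dist}(y,-F_j)\big)_{0\le j<n},
\]
where a component is set to zero if $F_j$ is empty. By Lemma \ref{noret} it never vanishes, which contradicts the Borsuk--Ulam theorem. So $F_n\neq\emptyset$. This proves both $\M_n\cap\partial\mathcal S\ne\emptyset$ and $m_n=n+1$. \qed

\section{Open-loop stabilization of the solitons}\label{s6}

We prove Theorem \ref{thm4}. Let $Q=Q_n$. By \eqref{fix}, the tangent space $\mathcal T$ of $\M_n$ at $(Q,0)$ consists of the $f$ such that $e^{tA_Q}f\in X([0,\infty))$. It is invariant under the group $e^{tA_Q}$ and has codimension $n+1$. We claim that $\mathcal T$ and the states
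\[
R(h)=\int_0^1e^{(1-s)A_Q}(0,h(s))\,ds,\qquad h\in C_c^\infty((0,1)\times\omega)\text{ radial},
\]
together span $\Hr$.

Let $\Lambda$ be the space of complex linear functionals that vanish on both. The annihilator of $\mathcal T$ is finite dimensional and invariant, so $t\mapsto\gamma\circ e^{tA_Q}$ is analytic for $\gamma\in\Lambda$. Hence $\gamma(e^{tA_Q}(0,g))=0$ for all $t\in\R$ and all radial $g\in C^\infty_c(\omega)$. Thus $\Lambda$ is invariant. If $\Lambda\ne\{0\}$, it contains a nonzero functional $\gamma(z)=\jp{\phi_1,z_1}+\jp{\phi_2,z_2}$, with $(\phi_1,\phi_2)\in H^{-1}\times L^2$, such that $\gamma\circ A_Q=\nu\gamma$ for some $\nu\in\mathbb C$. Then
\[
\phi_1=(\nu+a)\phi_2,\qquad(L+\nu a+\nu^2)\phi_2=0,\qquad\phi_2=0\text{ on }\omega .
\]
Unique continuation gives $\gamma=0$, a contradiction. The claim follows.

Choose $h_0,\dots,h_n$ such that the $R(h_k)$ span a complement of $\mathcal T$. Let $\Theta(u[0],l)$ be the state at time $1$ under the force $\sum l_kh_k$. This map is analytic, and $\partial_{l_k}\Theta=R(h_k)$ at $((Q,0),0)$. By the implicit function theorem, the condition $\Theta(u[0],l)\in\M_n$ has an analytic local solution $l=l(u[0])$ vanishing at $(Q,0)$. This gives \eqref{res}. The uniform bound follows from the local Lipschitz continuity of $\xi\mapsto z(\xi)\in X$.

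Finally, suppose that only $d\le n$ profiles are used. The map $\Theta$ is a submersion, since it is a local diffeomorphism in its first variable. So $\Theta^{-1}(\M_n)$ has codimension $n+1$ in $\Hr\times\R^d$. Its projection to $\Hr$ is a Fredholm map of index $d-n-1<0$, whose image is meager by the Sard--Smale theorem. \qed

\section{Further comments}\label{s7}

The main open question is the case $a=0$. Our constants are not uniform as $a\to0$. One would first have to exclude localized non-radiating solutions of \eqref{KG} which are not static. Theorem \ref{thm-an} shows that such a solution would be analytic in space and could not be at rest on any open set.

Without symmetry, we do not know whether $\mathcal E$ is always a single point, or whether passing radiation can push a soliton slowly along a family of equilibria. It would also be interesting to replace the internal damping by the boundary condition of \cite{KX} on an obstacle, and to decide which of the manifolds $\M_j$ accumulate on a given $\M_n$.

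\appendix
\section{Proof of Lemma \ref{led} and Lemma \ref{bdd}}\label{app}

\begin{proof}[Proof of Lemma \ref{led}]
Let $|t|\ge1$ and write $\rho=\rho\chi(8x/t)+\rho(1-\chi(8x/t))$. Multiplication by the second term has norm $O(|t|^{-3})$ on $\HH$. For $|x|\le|t|/2$, the convolution kernel of $\jp\nabla^{-1}\sin(t\jp\nabla)$ is a constant multiple of $J_1(s)/s$, where $s=\sqrt{t^2-|x|^2}$ and $J_1$ is the Bessel function. It is $O(|t|^{-3/2})$ together with all its derivatives. Since $\rho$ lies in every space $H^k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bdd}]
Let $y=\|u\|_{L^2}^2$ and $p=y'/2=\int uu_t$. Then
\begin{equation}\label{vir}
p'=3\|u_t\|_{L^2}^2+\|u\|_{H^1}^2-4E-\int auu_t .
\end{equation}

\emph{The energy is nonnegative.} Otherwise, after a time translation, $b=-2E(u[0])>0$. For $T,\sigma>0$ define on $[0,T]$ the positive function
\[
G(t)=y+\int_0^t\!\!\int au^2+(T-t)\int au(0)^2+b(t+\sigma)^2,
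\]
and put $H=\|u_t\|_{L^2}^2+\int_0^t\!\int au_t^2+b$. We have $G'/2=p+\int_0^t\!\int auu_t+b(t+\sigma)$, so $(G'/2)^2\le GH$. By \eqref{vir}, $G''\ge6H$. Thus $GG''\ge\frac32(G')^2$, that is, $G^{-1/2}$ is concave. Its positivity at $T$ gives $TG'(0)<2G(0)$, or
\[
T\big(p(0)+b\sigma\big)<y(0)+T\int au(0)^2+b\sigma^2 .
\]
This is false if first $\sigma$ and then $T$ are large.

\emph{The $L^2$ bound.} Let $E_0=E(u[0])$, $\alpha=\|a\|_{L^\infty}$, $K=1+\alpha E_0/2$ and $Z=p+\frac\alpha2(E_0-E)$. Then $p\le Z\le p+K$, and \eqref{vir} gives
\begin{equation}\label{Zineq}
Z'\ge3\|u_t\|_{L^2}^2+\tfrac12\|u\|_{H^1}^2-4E_0 .
\end{equation}
Let $y_*=\max(y(0),8E_0+2)$. Where $y\ge y_*$ we have $Z'\ge1+3p^2/y$.

Suppose that $y\ge y_*$ and $Z\ge10K$ at some time. Then $p\ge0.9Z>0$, so $y$ and $Z$ increase and both conditions persist. From then on $Z'/Z\ge1.35\,y'/y$. Hence $y'\ge1.8Z\ge cy^{1.35}$, which is impossible for a global solution. So $Z<10K$ wherever $y\ge y_*$.

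On a component of $\{y>y_*\}$, the function $Z$ starts from a nonnegative value and $Z'\ge1$. The component therefore has length at most $10K$, and $y'\le20K$ on it. Thus $y\le y_*+200K^2$.

\emph{The energy norm.} By the mean value theorem, every unit interval contains a time at which $|p|\le C(M)$. Let $e(t)=\|u[t]\|^2$. Integrating \eqref{Zineq} between two such times, or from $0$, gives $\int_t^{t+1}e\le C(M)$. Finally $e'\le2\int u^3u_t\le Ce^2$, so that $e(t)\le e(s)\exp(C\int_s^te)$ for $s\le t$. Take $s=0$ if $t\le1$, and otherwise average over $s\in[t-1,t]$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AIN} L. Aloui, S. Ibrahim, K. Nakanishi, Exponential energy decay for damped Klein--Gordon equation with nonlinearities of arbitrary growth, \emph{Comm. PDE} 36 (2011).
\bibitem{BRS} N. Burq, G. Raugel, W. Schlag, Long time dynamics for damped Klein--Gordon equations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).
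\bibitem{BRS2} N. Burq, G. Raugel, W. Schlag, Long time dynamics for weakly damped nonlinear Klein--Gordon equations, arXiv:1801.06735.
\bibitem{BZ} N. Burq, M. Zworski, Geometric control in the presence of a black box, \emph{J. Amer. Math. Soc.} 17 (2004).
\bibitem{Ca} T. Cazenave, Uniform estimates for solutions of nonlinear Klein--Gordon equations, \emph{J. Funct. Anal.} 60 (1985).
\bibitem{CMY} R. C\^ote, Y. Martel, X. Yuan, Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation, \emph{Arch. Ration. Mech. Anal.} 239 (2021).
\bibitem{DS} R. Donninger, W. Schlag, Numerical study of the blowup/global existence dichotomy for the focusing cubic nonlinear Klein--Gordon equation, \emph{Nonlinearity} 24 (2011).
\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, \emph{Camb. J. Math.} 1 (2013).
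\bibitem{En} V. Enss, Asymptotic completeness for quantum mechanical potential scattering I, \emph{Comm. Math. Phys.} 61 (1978).
\bibitem{F} E. Feireisl, Finite energy travelling waves for nonlinear damped wave equations, \emph{Quart. Appl. Math.} 56 (1998).
\bibitem{GK} J. G\'omez, J. Krieger, Effective threshold dynamics for the cubic nonlinear Klein--Gordon equation in three dimensions, arXiv:2610.41718.
\bibitem{HR} J. Hale, G. Raugel, Regularity, determining modes and Galerkin methods, \emph{J. Math. Pures Appl.} 82 (2003).
\bibitem{IMN} S. Ibrahim, N. Masmoudi, K. Nakanishi, Scattering threshold for the focusing nonlinear Klein--Gordon equation, \emph{Anal. PDE} 4 (2011).
\bibitem{JL} R. Joly, C. Laurent, Stabilization for the semilinear wave equation with geometric control condition, \emph{Anal. PDE} 6 (2013).
\bibitem{KV} R. Killip, M. Visan, The defocusing energy-supercritical nonlinear wave equation in three space dimensions, \emph{Trans. Amer. Math. Soc.} 363 (2011).
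\bibitem{KX} J. Krieger, S. Xiang, Boundary stabilization of focusing NLKG near unstable equilibria: radial case, arXiv preprint (2020).
\bibitem{Le} H. Levine, Some additional remarks on the nonexistence of global solutions to nonlinear wave equations, \emph{SIAM J. Math. Anal.} 5 (1974).
\bibitem{LZ} Z. Li, L. Zhao, Asymptotic decomposition for nonlinear damped Klein--Gordon equations, arXiv:1511.00437.
\bibitem{NS} K. Nakanishi, W. Schlag, \emph{Invariant Manifolds and Dispersive Hamiltonian Evolution Equations}, EMS, 2011.
\bibitem{PS} L. Payne, D. Sattinger, Saddle points and instability of nonlinear hyperbolic equations, \emph{Israel J. Math.} 22 (1975).
\bibitem{SW} A. Soffer, M. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent. Math.} 136 (1999).
\bibitem{Tang} M. Tang, Uniqueness of bound states to $\Delta u-u+|u|^{p-1}u=0$ in $\R^n$, $n\ge3$, arXiv:2409.06915.
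\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, \emph{Dyn. Partial Differ. Equ.} 4 (2007).
\bibitem{WW} J. Wei, T. Weth, Radial solutions and phase separation in a system of two coupled Schr\"odinger equations, \emph{Arch. Ration. Mech. Anal.} 190 (2008).
\end{thebibliography}

\end{document}
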